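\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Fix}{\mathrm{Fix}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ex}{Example}

\begin{document}

\title[Smooth actions of Thompson's groups]{Commuting conjugates, fixed points and smooth actions of Thompson's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Ghys--Sergiescu rigidity theorem from the circle to closed manifolds of every dimension. For an action of Thompson's group $T$ by $C^{1+\alpha}$ diffeomorphisms on a closed $n$-manifold, each point of the manifold determines, continuously and equivariantly, at most $n$ points of the circle. The point is fixed by all elements of $T$ that are trivial near these points. It follows that $T$ acts trivially on connected manifolds of non-zero Euler characteristic. The same description is obtained for Thompson's group $F$. We also show that every $C^1$ action of $F$ on a closed manifold preserves a probability measure.
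\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to describe the differentiable actions of Thompson's groups $F$ and $T$ on closed manifolds of arbitrary dimension. We state the results first. Their relation to earlier work and the ideas of the proofs are discussed afterwards.

Recall that $T$ is the group of orientation-preserving piecewise affine homeomorphisms of $S^1=\R/\Z$ that preserve the dyadic points and have dyadic break points and slopes in $2^{\Z}$. The stabilizer of $0$ is the group $F$. In what follows, $(G,X)$ stands either for $(T,S^1)$ or for $(F,(0,1))$. The derived group of a group $H$ is denoted by $H'$. Thus $T'=T$, while $F'$ consists of the elements of $F$ with compact support in $(0,1)$. For a closed set $A\subset X$, let
$$
G^A=\{g\in G' \; ; \; g \mbox{ is the identity on a neighborhood of } A\} \, .
$$
Our main result is the following.

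\vspace{0.2cm}

\noindent {\bf Theorem~A}. {\sl Let $G$ act by $C^{1+\alpha}$ diffeomorphisms, $\alpha>0$, on a closed manifold $M$ of dimension $n$. There is a unique map $\sigma$ from $M$ to the finite subsets of $X$ such that, for all $x\in M$ and $g\in G$,
$$
\sigma(gx)=g(\sigma(x)) \qquad \mbox{and} \qquad G^{\sigma(x)} \mbox{ fixes } x \, .
$$
The map $\sigma$ is continuous, and $\sigma(x)$ has at most $n$ points. If $G=T$, $M$ is connected and the action is not trivial, then $\sigma(x)$ is never empty.}

\vspace{0.2cm}

\noindent {\bf Remark}. Continuity means that, when $x_m\to x$, every point of $\sigma(x)$ is a limit of points $p_m\in\sigma(x_m)$, and every accumulation point in $X$ of the sequence of sets $\sigma(x_m)$ lies in $\sigma(x)$. For $G=F$, points may disappear at the ends of $(0,1)$. The bound $n$ is attained in every dimension, see Section~\ref{sec.examples}.

\vspace{0.2cm}

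By Theorem~A, the stabilizer of $x$ lies between $G^{\sigma(x)}$ and the stabilizer of the set $\sigma(x)$. The first group is normal in the second, with virtually abelian quotient. So every orbit is an orbit of configurations of at most $n$ points of $X$, up to a virtually abelian group of germs. In particular no orbit is free.

The starting point of the proof is a fixed point property, which holds in class $C^1$ and for many other groups. A subgroup $K$ of a group $\Gamma$ will be called {\it doubling}\, if there are $s_0,s_1\in\Gamma$ such that $s_0Ks_0^{-1}$ and $s_1Ks_1^{-1}$ are contained in $K$ and commute with each other. The typical example is the subgroup of a group of homeomorphisms formed by the elements supported in an open set $U$, when $U$ contains two disjoint translates of itself.

\vspace{0.2cm}

\noindent {\bf Theorem~B}. {\sl Let $\Gamma$ act by $C^1$ diffeomorphisms on a closed manifold, and let $K\subset\Gamma$ be a doubling subgroup. Then every non-empty closed $\Gamma$-invariant set contains a point fixed by all of $K'$.}

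\vspace{0.2cm}

\noindent {\bf Remark}. Theorem~B suffices to treat minimal sets of $C^1$ actions of $F$ and $T$, see Section~\ref{sec.examples}. We do not know whether Theorem~A holds in class $C^1$. The H\"older condition enters only in Lemma~\ref{flatblock}.

\vspace{0.2cm}

We turn to the background. Ghys and Sergiescu \cite{GS} showed that the action of $T$ on the circle is topologically conjugate to a $C^\infty$ action, and that every non-trivial $C^2$ action of $T$ on the circle is semi-conjugate to the standard one. Thus $T$ is a finitely presented infinite simple group of diffeomorphisms. It is one of the basic non-linear examples in the study of large groups acting on manifolds, see \cite{Fi}. In dimension one this rigidity has been extended to continuous actions of $T$ \cite{LM}, and to $C^1$ actions of $F$ and many related groups \cite{BMRT}. The problem addressed here is whether any of it survives in higher dimension, where no order structure is available.

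Two results come closest to Theorem~A. Le Boudec and Matte Bon \cite{LM} proved that a non-trivial minimal action of $T$ on a compact space either is topologically free or has the circle as a factor. Chen and Mann \cite{CM} classified the orbits of continuous actions of the full groups $\mathrm{Homeo}_0(V)$ and $\mathrm{Diff}^r_0(V)$ on manifolds: they are images of coverings of configuration spaces of $V$. (See \cite{Gh91}, \cite{Hur} for the origin of that problem and for automatic continuity.) The first result gives no information on free orbits. The second uses the topology of the acting group, whose orbits must have finite dimension. Theorem~A is the counterpart of the Chen--Mann classification for a countable group. It assumes no minimality, no invariant measure and no bound on the dimension.

Here are two applications. First, a closed connected manifold with a non-trivial $C^{1+\alpha}$ action of $T$ has Euler characteristic zero (Corollary~\ref{euler}). The second concerns Ghys's question whether a group of diffeomorphisms of a closed manifold without non-abelian free subgroups must preserve a probability measure, see \cite{Fi}. Margulis \cite{Ma} proved this for the circle. A counterexample would have to be non-amenable. The natural candidates are the piecewise projective groups of Monod \cite{Mo} and of Lodha and Moore \cite{LoMo}, and the group $F$ itself. Indeed $F$ has no non-abelian free subgroups \cite{BS}, and proofs of its non-amenability have recently appeared \cite{OA}, \cite{Ju}. Corollary~\ref{measure} shows that all these groups preserve a measure whenever they act by $C^1$ diffeomorphisms on a closed manifold. We make no claim about Ghys's question for other groups, and we do not use \cite{OA}, \cite{Ju}.

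The proofs run as follows. A doubling subgroup contains $N=2^l$ commuting conjugates of itself, with conjugating words of length $l$. Take a random product of one element from each conjugate. The space of Euclidean structures on a tangent space has non-positive curvature (a fact often used for derivative cocycles, see e.g. \cite{FS}). Hence an inequality of Enflo \cite{En} applies, and the quotient of two such products has derivative $e^{o(N)}$. There are exponentially many products, so many of these quotients almost fix a common point. A commutator of two suitable ones lies in a single conjugate of $K$. This gives Theorem~B.

For Theorem~A, approximate fixed points must be turned into exact ones, at every point of $M$. We use the principle that a commutator of maps close to the identity is much closer to the identity. It goes back to Zassenhaus. The linearized form used here is that of Thurston's stability theorem \cite{Th}, and its iteration is in the manner of Ghys \cite{Gh93}. Since $F'$ is perfect, the principle shows that a small non-zero displacement can be greatly increased by moving slightly along the orbit. A maximum principle for the product of $N$ displacements then shows that one of them vanishes. The sharp bound $n$ comes from a comparison of entropy and Lyapunov exponents for commuting maps, of the kind found in \cite{Hu}.

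Section~\ref{sec.basic} contains the basic material and the statement of the main technical result, Theorem~\ref{technical}. Theorems~A and~B are deduced from it in Section~\ref{sec.proofs}. Examples and corollaries are in Section~\ref{sec.examples}. Sections~\ref{sec.towards} and~\ref{sec.technical} prove Theorem~\ref{technical}.

\section{Basic notions}
\label{sec.basic}

Manifolds are smooth and of positive dimension. A closed manifold $M$ is always embedded in some $\R^d$. Distances $|x-y|$ are Euclidean, and $B(x,R)$ is the closed ball in $M$ for this distance. For $r\le 1$, the manifold $M$ can be partitioned into $O(r^{-n})$ sets of diameter at most $r$, where $n=\dim M$.

Let $\Pi_p$ be the orthogonal projection on $T_pM$. If $g$ is a $C^1$ diffeomorphism of $M$ and $x,x'\in B(p,R)$, then
\begin{equation}
\begin{array}{rcl}
x-x' & = & \Pi_p(x-x')+O(R)\,|x-x'| \, ,\\[2pt]
gx-gx' & = & D_pg\,\Pi_p(x-x')+o(1)\,|x-x'|
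\end{array}
\label{taylor}
\end{equation}
as $R\to 0$, uniformly in $p$. We write $[a,b]=aba^{-1}b^{-1}$.

\subsection{Thompson's groups and the support of a point}

By an {\it arc}\, we mean a compact arc of $X$ with two distinct dyadic end points. We write $J\Subset I$ when $J$ lies in the interior of $I$. Let $G_I$ be the group of elements of $G$ that are the identity outside the arc $I$. The following facts are standard, see \cite{CFP}.
\begin{itemize}
\item[(a)] The group $T$ is simple. The group $G_I$ is isomorphic to $F$. It has two generators, and all its proper quotients are abelian. Its derived group $G_I'$ is infinite and simple, and consists of the elements that are trivial near the ends of $I$. So $G_J\subset G_I'$ if $J\Subset I$.
\item[(b)] The group $F$ acts transitively on increasing $k$-tuples of dyadic points of $(0,1)$, for every $k$. On an arc $J\Subset I$, every element of $G_I$ coincides with some element of $G_I'$.
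\end{itemize}
We shall also need two consequences.
\begin{itemize}
\item[(c)] Every finite-dimensional linear representation of $G_I$ is trivial on $G_I'$.
\item[(d)] If $I,J$ are arcs whose interiors meet and whose union is an arc, then $G_I$ and $G_J$ generate $G_{I\cup J}$.
\end{itemize}
For (c), note that finitely generated linear groups are residually finite, whereas $G_I$ is not. So the representation is not faithful, and its image is abelian. For (d), assume that neither arc contains the other and choose a dyadic point $p$ interior to both. After composing with an element of $G_I$ or $G_J$, a given element of $G_{I\cup J}$ fixes $p$. It then splits at $p$ as a product of an element of $G_I$ and an element of $G_J$.

\begin{defi}
\label{defsigma}
Let $G$ act by homeomorphisms on $M$. The {\it support}\, $\sigma(x)$ of $x\in M$ is the complement in $X$ of the union of the interiors of all arcs $I$ such that $G_I$ fixes $x$.
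\end{defi}

The set $\sigma(x)$ is closed, and $\sigma(gx)=g(\sigma(x))$.

\begin{lemma}
\label{fragment}
The group $G^{\sigma(x)}$ fixes $x$. If $x_m\to x$, every point of $\sigma(x)$ is a limit of points $p_m\in\sigma(x_m)$.
\end{lemma}

\begin{proof}
By compactness and (d), $G_I$ fixes $x$ for every arc $I$ disjoint from $\sigma(x)$. If $G=T$ and $\sigma(x)=\emptyset$, these groups generate a non-trivial normal subgroup, hence all of $T$. In all other cases, an element of $G^{\sigma(x)}$ is supported in finitely many disjoint arcs avoiding $\sigma(x)$. It is a product of elements of the corresponding groups $G_I$, so it fixes $x$.

Now let $p\in\sigma(x)$ be interior to an arc $I$. The group $G_I$ does not fix $x$, so it does not fix $x_m$ for large $m$. By the above, $\sigma(x_m)$ meets $I$.
\end{proof}

The whole difficulty of Theorem~A is to show that $\sigma(x)$ is small. A priori it could be all of $X$.

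\subsection{Doubling subgroups}

Let $K\subset\Gamma$ be doubling, with $s_0,s_1$ as in the definition. Let $W_l=\{0,1\}^l$, ordered lexicographically. For $w=w_1\cdots w_l\in W_l$ and $a\in K$, put
$$
s_w=s_{w_1}\cdots s_{w_l} \qquad \mbox{and} \qquad a_w=s_w\,a\,s_w^{-1} \, .
$$
The $2^l$ groups $s_wKs_w^{-1}$ lie in $K$ and commute pairwise. Therefore
$$
P_l:K^{W_l}\longrightarrow K\, , \qquad P_l(h)=\prod_{w\in W_l} h(w)_w
$$
is a homomorphism. For example, each $G_I$ is doubling in $G$: take for $s_0,s_1$ elements sending $I$ onto two disjoint arcs contained in $I$.

If $h_0,h_1$ are the two halves of $h$, then
\begin{equation}
P_l(h)=s_1P_{l-1}(h_1)s_1^{-1}\,s_0P_{l-1}(h_0)s_0^{-1}\, .
\label{recursion}
\end{equation}
Iterating this formula expresses $P_l(h)$ as a word made of the $2^l$ letters $h(w)$ and of fewer than $4\cdot 2^l$ letters $s_0^{\pm1},s_1^{\pm1}$. We call it the {\it standard word}\, for $P_l(h)$.

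Both main theorems rest on the following statement.

\begin{theorem}
\label{technical}
Let $\Gamma$ act by $C^1$ diffeomorphisms on a closed $n$-manifold $M$, and let $K\subset\Gamma$ be doubling. Let $S\subset K$ be a set of $q\ge 2$ elements containing the identity, and let $\eta>0$. The following holds for all sufficiently large $l$, with $N=2^l$.

Let $y$ be any point of $M$. Choose $h\in S^{W_l}$ and $w\in W_l$ uniformly and independently, and set $x=s_w^{-1}P_l(h)\,y$. Then, with probability at least $1-22nq\eta$,
$$
|[a,b]x-x|\le e^{-\eta N/2} \qquad \mbox{for all } a,b\in S \, .
$$
\end{theorem}

\subsection{Commutators of maps close to the identity}

For a bijection $g$ of $M$, write $u_g(x)=gx-x\in\R^d$. We say that $g$ is {\it $\kappa$-flat}\, on a subset of $M$ if $u_g$ is $\kappa$-Lipschitz there. We always assume $\kappa\le 1$, so that $g$ is $2$-Lipschitz on that subset. The next lemma is the estimate underlying \cite{Th}.

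\begin{lemma}
\label{linearize}
Let $g$ be a word of length $\ell$ in bijections $g_1^{\pm1},\ldots,g_k^{\pm1}$ of $M$, in which each $g_i$ has total exponent zero. Suppose that every $g_i^{\pm1}$ moves $x$ by at most $r$ and is $\kappa$-flat on $B(x,2^\ell r)$. Then $|gx-x|\le 2^\ell\kappa r$.
\end{lemma}

\begin{proof}
Write $g=f_\ell\cdots f_1$, and put $x_0=x$ and $x_j=f_jx_{j-1}$. By induction, $|x_j-x|\le(2^j-1)r$. We have $gx-x=\sum_j u_{f_j}(x_{j-1})$. This differs from $\sum_j u_{f_j}(x)$ by at most $(2^\ell-1-\ell)\kappa r$. The terms of the last sum can be grouped in pairs
$$
u_f(x)+u_{f^{-1}}(x)=u_f(x)-u_f(f^{-1}x)\, ,
$$
each of norm at most $\kappa r$.
\end{proof}

\begin{lemma}
\label{contraction}
Let $L$ be a group isomorphic to $F$, and let $c\in L'$ be non-trivial. There are a finite symmetric set $\Omega\subset L$ and a constant $C_0\ge 1$ with the following property, for every action of $L$ on $M$. Put $D(x)=|cx-x|$. Suppose that every element of $\Omega$ is $\kappa$-flat on $B(x,R)$ and moves $x$ by at most $R/C_0$. Then there is $g\in\Omega$ such that $cg\in\Omega$ and
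$$
D(x)\le C_0\,\kappa\,D(gx)\, .
$$
\end{lemma}

\begin{proof}
The group $L'$ is perfect and is generated by the conjugates of $c$. Hence $c$ is a word, of length $\ell$ say, in finitely many conjugates $c_i=g_i^{-1}cg_i$ and their inverses, with all total exponents zero. Let $\Omega$ consist of the elements $g_i$, $cg_i$, $c_i$ and their inverses, and let $C_0=2^{\ell+2}$.

The points $g_ix$, $cg_ix$ and $c_ix$ lie in $B(x,R)$. So
$$
|c_ix-x|=|g_i^{-1}(cg_ix)-g_i^{-1}(g_ix)|\le 2D(g_ix)
$$
and $|c_i^{-1}x-x|\le 2|c_ix-x|$. Thus $r=\max_i|c_i^{\pm1}x-x|$ is at most $4\max_iD(g_ix)$. Since also $2^\ell r\le R$, Lemma~\ref{linearize} gives the result.
\end{proof}

\section{Proof of Theorems~A and~B}
\label{sec.proofs}

Theorem~\ref{technical} is assumed throughout this section. Theorem~B follows quickly.

\begin{proof}[Proof of Theorem~B]
Let $Y$ be a non-empty closed invariant set, and let $S\subset K$ be as in Theorem~\ref{technical}. Apply that theorem to some $y\in Y$ with $\eta<1/(22nq)$, and let $l\to\infty$. By compactness, some point of $Y$ is fixed by all $[a,b]$ with $a,b\in S$. As $S$ is arbitrary, the finite intersection property gives a point of $Y$ fixed by all commutators of $K$.
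\end{proof}

We now work towards Theorem~A. The first step shows that a group fixes a point to infinite order as soon as a slightly larger group almost fixes it.

\begin{lemma}
\label{infiniteorder}
Let $J\Subset I$ be arcs, and let $G_I$ act by $C^1$ diffeomorphisms on a closed manifold $M$. Let $\Delta(x)$ be the largest displacement of $x$ under a fixed finite generating set of $G_I$. For every $c\in G_J'$ and every $A\ge 1$, there is $C$ such that
$$
|cx-x|\le C\,\Delta(x)^A \qquad \mbox{for all } x\in M \, .
$$
\end{lemma}

\begin{proof}
We may assume that $c$ is not trivial. Let $\Omega$, $C_0$ and $D$ be given by Lemma~\ref{contraction} for $L=G_J$, and put $\kappa=2^{-A}/C_0$. By (a) and (c), the elements of $G_J$ have derivative equal to the identity at every $p\in\Fix(G_I)$. By (\ref{taylor}), there is $R>0$ such that all elements of $\Omega$ are $\kappa$-flat on $B(p,3R)$ for all such $p$.

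It is enough to treat points $x$ with $\Delta(x)$ positive and small. By compactness, such a point is within distance $R$ of $\Fix(G_I)$. So the elements of $\Omega$ are $\kappa$-flat on $B(x,2R)$. They move $x$ by at most $r=C'\Delta(x)$, where $C'$ does not depend on $x$.

Starting from $x_0=x$, we construct points $x_j$ with $|x_j-x|\le(2^j-1)r$. Suppose that $x_j$ is constructed and that $2^jr\le R/C_0$. Then $B(x_j,R)\subset B(x,2R)$, and the elements of $\Omega$ move $x_j$ by at most $r+|x_j-x|\le 2^jr$. Lemma~\ref{contraction} provides $x_{j+1}=gx_j$, with $g\in\Omega$, such that $D(x_j)\le 2^{-A}D(x_{j+1})$. The construction stops at the first $j$ with $2^jr>R/C_0$. For this $j$,
$$
D(x)\le 2^{-Aj}\,\mathrm{diam}\,M\le(C_0r/R)^A\,\mathrm{diam}\,M\, . \qedhere
$$
\end{proof}

Fix arcs $I_3\Subset I_2\Subset I_1\Subset I_0$ in $(0,1)$. Let $K=G_{I_0}$, and let $s_0,s_1\in F$ send $I_0$ onto two disjoint arcs contained in $I_0$. Fix a non-trivial $c\in G_{I_3}'$. Let $\Omega\subset G_{I_3}$ and $C_0$ be given by Lemma~\ref{contraction}. As before, $N=2^l$.

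Theorem~\ref{technical} concerns a random point in the orbit of $y$. Lemma~\ref{infiniteorder} gives enough room to come back to $y$ itself.

\begin{lemma}
\label{smallblock}
Let $G$ act by $C^1$ diffeomorphisms on a closed manifold $M$. If $l$ is large enough, then for every $y\in M$ there is $w\in W_l$ such that $|g_wy-y|\le e^{-N}$ for all $g\in\Omega$.
\end{lemma}

\begin{proof}
Let $\Delta$ be defined by two generators of $G_{I_1}$. As $G_{I_1}\subset K'$, they are products of commutators of elements of a finite set $S\subset K$ containing the identity. Let $q=|S|$, and fix $\eta>0$ with $22nq\eta<1/q$. The event $h(w)=1$ has probability $1/q$. So Theorem~\ref{technical} gives $h$ and $w$ with $h(w)=1$ such that $x=s_w^{-1}P_l(h)y$ satisfies
$$
\Delta(x)=O(e^{-\eta N/2})\, .
$$
Here and below, constants do not depend on $y$ or $l$.

Let $Q=P_l(h)^{-1}s_w$. Using the standard word, we see that $Q$ is $e^{C_1N}$-Lipschitz for some constant $C_1$. We have $Qx=y$. Since $h(w)=1$, the element $P_l(h)$ commutes with $g_w$ for $g\in\Omega$, and hence $Qgx=g_wy$. Now $\Omega\subset G_{I_2}'$, so Lemma~\ref{infiniteorder} applies to $I_2\Subset I_1$. For every fixed $A$ it yields
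$$
|g_wy-y|\le e^{C_1N}|gx-x|=O(e^{C_1N-A\eta N/2})\, .
$$
Choose $A$ with $A\eta/2>C_1+1$.
\end{proof}

For the rest of the section, $G$ acts by $C^{1+\alpha}$ diffeomorphisms on the closed $n$-manifold $M$, with $0<\alpha\le 1$. Put
$$
\tau=e^{-N/2} \qquad \mbox{and} \qquad \kappa=\tau^{\alpha/2}\, .
$$
Extend the finitely many diffeomorphisms in $\Omega\cup\{s_0^{\pm1},s_1^{\pm1}\}$ to compactly supported $C^{1+\alpha}$ maps $\R^d\to\R^d$. For $g\in\Omega$ and $w\in W_l$, the map $g_w$ is a composition of $2l+1$ of them. By the chain rule, there is a constant $C_2$ such that the norm and the $\alpha$-H\"older constant of $Dg_w$ are at most $N^{C_2}$.

\begin{lemma}
\label{flatblock}
If $l$ is large enough, then for every $y\in M$ there is $w\in W_l$ such that every $g_w$, $g\in\Omega$, moves $y$ by at most $\tau^2$ and is $\kappa$-flat on $B(y,\tau)$.
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_n$ be an orthonormal basis of $T_yM$, and choose $y_i\in M$ with $y_i=y+\tau e_i+O(\tau^2)$. Apply Lemma~\ref{smallblock} to the diagonal action on $M^{n+1}$ and to the point $(y,y_1,\ldots,y_n)$. We obtain $w$ such that, for each $g\in\Omega$, the map $u=g_w-\mathrm{id}$ has norm at most $\tau^2$ at these $n+1$ points.

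For $x,x'$ within distance $2\tau$ of $y$, we have
\begin{equation}
u(x)-u(x')=D_yu\,(x-x')+O(N^{C_2}\tau^\alpha)\,|x-x'|\, .
\label{holder}
\end{equation}
Taking $x=y_i$ and $x'=y$ gives $D_yu\,e_i=O(N^{C_2}\tau^\alpha)$. For $x,x'\in B(y,\tau)$, the component of $x-x'$ normal to $T_yM$ is $O(\tau)|x-x'|$, by (\ref{taylor}). So (\ref{holder}) shows that $u$ is $O(N^{C_2}\tau^\alpha)$-Lipschitz on $B(y,\tau)$. This constant is less than $\kappa$ for large $l$.
\end{proof}

We can now pass from small displacements to exact fixed points.

\begin{prop}
\label{exact}
If $l$ is large enough, every point of $M$ is fixed by $c_w$ for some $w\in W_l$.
\end{prop}

\begin{proof}
Let $D_v(x)=|c_vx-x|$ and $\theta=\tau^{3/2}$. Consider the continuous function
$$
\Psi(x)=\prod_{v\in W_l}\min\{D_v(x),\theta\}\, .
$$
We must show that $\Psi$ vanishes identically. Suppose that it attains a positive maximum at $y$, and let $w$ be given by Lemma~\ref{flatblock}. Apply Lemma~\ref{contraction} to the action $g\mapsto g_w$ of $G_{I_3}$, with $R=\tau$. It gives $g\in\Omega$ with $cg\in\Omega$ such that $y'=g_wy$ satisfies
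$$
D_w(y')\ge D_w(y)/(C_0\kappa)\, .
$$
Moreover $D_w(y')=|(cg)_wy-g_wy|\le 2\tau^2<\theta$. So passing from $y$ to $y'$ multiplies the factor of index $w$ in $\Psi$ by at least $1/(C_0\kappa)$.

Let $v\ne w$. Since $c_v$ and $g_w$ commute,
$$
D_v(y')=|g_w(c_vy)-g_w(y)|\, .
$$
If $D_v(y)\le\tau$, flatness gives $D_v(y')\ge(1-\kappa)D_v(y)$. If $D_v(y)>\tau$, the Lipschitz bound for $g_w^{-1}$ gives $D_v(y')\ge N^{-C_2}\tau\ge\theta$. In both cases the factor of index $v$ is multiplied by at least $1-\kappa$. Therefore
$$
\Psi(y')\ge\frac{(1-\kappa)^N}{C_0\kappa}\,\Psi(y)\, .
$$
Since $\kappa=e^{-\alpha N/4}$, this exceeds $\Psi(y)$ for large $l$, a contradiction.
\end{proof}

\begin{corol}
\label{bounded}
The cardinality of $\sigma(x)$ is bounded independently of $x\in M$.
\end{corol}

\begin{proof}
Fix $l$ as in Proposition~\ref{exact}, and suppose that $\sigma(x)$ contains $N$ points of $(0,1)$. The $N$ arcs $J_w=s_w(I_3)$ are disjoint. By (b), after moving $x$ by an element of $F$, we may assume that $\sigma(x)$ meets the interior of each of them. By (a), none of the groups $G_{J_w}'$ then fixes $x$.

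The group $G_{J_w}'$ is generated by conjugates of $c_w$. So there is $f^{(w)}\in G_{J_w}$ such that $c_w$ moves $f^{(w)}x$. Elements with different indices commute, so every $c_w$ moves the point $(\prod_v f^{(v)})x$. This contradicts Proposition~\ref{exact}.
\end{proof}

\begin{lemma}
\label{continuous}
The map $\sigma$ is continuous.
\end{lemma}

\begin{proof}
In view of Lemma~\ref{fragment}, it remains to exclude the following situation: $x_m\to x$, and points $p_m\in\sigma(x_m)$ converge to some $p\in X\setminus\sigma(x)$. By Corollary~\ref{bounded}, we may assume that the sets $\sigma(x_m)$ converge to a finite set $A\subset S^1$. Choose arcs $J\Subset I$ such that $G_I$ fixes $x$, the point $p$ is interior to $J$, and the ends of $J$ are not in $A$. By (c), the elements of $G_J$ have derivative equal to the identity at $x$.

Let $a_1,a_2$ generate $G_J$, and let $r_m=\max_i|a_i^{\pm1}x_m-x_m|$. Then $r_m\to 0$. Also $r_m>0$ for large $m$, because $p_m$ is interior to $J$. By (b), there is $b_i\in G_J'$ that coincides with $a_i$ near $A$. For large $m$, the element $a_i^{-1}b_i$ lies in $G^{\sigma(x_m)}$, so $a_ix_m=b_ix_m$.

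On the other hand, $b_i$ is a word in $a_1,a_2$ with total exponents zero. By (\ref{taylor}), the maps $a_i^{\pm1}$ are $o(1)$-flat on balls shrinking to $x$. Lemma~\ref{linearize} gives
$$
|a_ix_m-x_m|=|b_ix_m-x_m|=o(r_m)\, .
$$
As $a_i^{-1}$ is Lipschitz, the same estimate holds for $|a_i^{-1}x_m-x_m|$. Thus $r_m=o(r_m)$, which is absurd.
\end{proof}

The bound in Corollary~\ref{bounded} depends on the action. To replace it by $n$, we use the multiplicative ergodic theorem for $\Z^k$, see \cite{BRW}, in the following form. Consider a measurable $n$-dimensional linear cocycle over an ergodic probability-preserving action of $\Z^k$, bounded for each $t\in\Z^k$. Then there is a linear map $\chi:\R^k\to\R^n$ such that, for each $t\in\Z^k$, the Lyapunov exponents of $t$ are almost everywhere the coordinates of $\chi(t)$.

We also need a way to measure derivatives along words. If $\lambda_1,\ldots,\lambda_n$ are the singular values of $D_yg$, put
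$$
\delta(g,y)=\Big(\sum_i(\log\lambda_i)^2\Big)^{1/2} .
$$
Thus $\Vert D_yg\Vert\le e^{\delta(g,y)}$ and $\delta(g^{-1},gy)=\delta(g,y)$. The {\it cost}\, at $y$ of a word $f_m\cdots f_1$ is
$$
\Lambda=\sum_{j=1}^m\big(1+\delta(f_j,f_{j-1}\cdots f_1y)\big)\, .
$$
The next lemma is elementary and does not depend on Theorem~\ref{technical}.

\begin{lemma}
\label{cost}
Let $\Sigma$ be a finite set of $C^1$ diffeomorphisms of a closed manifold. For all sufficiently small $\rho>0$, the following holds. If a word $f_m\cdots f_1$ in $\Sigma$ has cost at most $\Lambda$ at $y$, and $|x-y|\le\rho e^{-\Lambda}$, then
$$
|f_j\cdots f_1x-f_j\cdots f_1y|\le e^\Lambda|x-y| \qquad (0\le j\le m)\, .
$$
\end{lemma}

\begin{proof}
By (\ref{taylor}), for small $\rho$ we have $|fx-fy|\le e^{1+\delta(f,y)}|x-y|$ whenever $f\in\Sigma$ and $|x-y|\le\rho$. Now use induction on $j$.
\end{proof}

\begin{lemma}
\label{sharp}
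For every $x\in M$, the set $\sigma(x)$ has at most $n$ points.
\end{lemma}

\begin{proof}
Suppose that some $\sigma(x)$ has $k>n$ points. Choose disjoint arcs $U_1,\ldots,U_k$ and arcs $V_i\Subset U_i$. We may assume that $\sigma(x)$ has one point in each $V_i$. Let $f_{i,0},f_{i,1}\in G_{U_i}$ map $V_i$ affinely onto its first and its last quarter. Let $\mathcal{C}_i\subset V_i$ be the Cantor set defined by these two contractions. We identify $\mathcal{C}_i$ with $\{0,1\}^\N$, so that $f_{i,\epsilon}$ inserts the symbol $\epsilon$ at the beginning of a sequence.

Let $Z$ be the set of $z\in M$ such that $\sigma(z)=\{p_1(z),\ldots,p_k(z)\}$ with $p_i(z)\in\mathcal{C}_i$. By Lemma~\ref{continuous}, $Z$ is compact and the maps $p_i$ are continuous. Applying long words in the $f_{i,\epsilon}$ to $x$ and passing to limits shows that $(p_1,\ldots,p_k)$ maps $Z$ onto $\prod_i\mathcal{C}_i$.

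On $\widehat Z=Z\times(\{0,1\}^\N)^k$, define commuting homeomorphisms $E_1,\ldots,E_k$ as follows. Let $\xi=(z,\omega_1,\ldots,\omega_k)$, and let $\epsilon$ be the first symbol of $p_i(z)$. Then $E_i$ replaces $z$ by $f_{i,\epsilon}^{-1}z$ and inserts $\epsilon$ at the beginning of $\omega_i$. This gives an action $t\mapsto E^t$ of $\Z^k$. The first coordinate of $E^t\xi$ is $g(t,\xi)z$, where $g$ is a cocycle with values in $\prod_iG_{U_i}$. For each $t$, it takes finitely many values.

The pairs $(\omega_i,p_i(z))$ define a factor map onto a product of $k$ two-sided shifts. The uniform Bernoulli measure on this product is ergodic under $\Z^k$. By the Markov--Kakutani theorem and ergodic decomposition, it lifts to an ergodic invariant measure $\nu$ on $\widehat Z$. Let $\chi:\R^k\to\R^n$ be associated with the cocycle $D_zg(t,\xi)$. Then
\begin{equation}
\lim_{m\to\infty}\frac1m\int\delta(g(mt,\xi),z)\,d\nu(\xi)=|\chi(t)|\, .
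\label{exponents}
\end{equation}

Since $k>n$, the kernel of $\chi$ contains a non-zero vector. After renumbering and changing sign, its first coordinate is positive. Lattice points closest to its large multiples have $|\chi(t)|$ bounded and $t_1$ arbitrarily large. Fix $0<\varepsilon<(\log 2)/(2n)$. By (\ref{exponents}), a multiple of such a lattice point gives $t\in\Z^k$ with $t_1>0$ and
$$
\int\big(1+\delta(g(t,\xi),z)\big)\,d\nu(\xi)\le\varepsilon t_1\, .
$$
Let $\Sigma$ be the set of values of $g(t,\cdot)$, and regard $g(mt,\xi)$ as a word of length $m$ in $\Sigma$. Its cost at $z$ has mean at most $\varepsilon t_1m$. So the cost is at most $2\varepsilon t_1m$ on a set $\calG_m\subset\widehat Z$ of measure at least $1/2$.

Let $\beta>0$ be smaller than the distance between any two cylinders of length $t_1$ in $\mathcal{C}_1$. Take $\rho$ as in Lemma~\ref{cost}. By Lemma~\ref{continuous}, we may assume that $\sigma(z')\cap U_1$ lies within $\beta$ of $p_1(z)$ whenever $z\in Z$, $z'\in M$ and $|z-z'|\le\rho$.

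Let $\xi\in\calG_m$ have first coordinate $z$, and let $z'\in Z$ satisfy $|z-z'|\le\rho e^{-2\varepsilon t_1m}$. We claim that $p_1(z)$ and $p_1(z')$ have the same first $mt_1$ symbols. Suppose that they share the first $jt_1$ symbols, with $j<m$. Then $g(jt,\xi)$ acts on both by deleting these symbols. By Lemma~\ref{cost}, the points $g(jt,\xi)z\in Z$ and $g(jt,\xi)z'$ are within distance $\rho$. Hence the two shifted sequences are within distance $\beta$, so they share their first $t_1$ symbols. The claim follows by induction.

Consequently, the first $mt_1$ symbols of $p_1$ take only $O(e^{2n\varepsilon t_1m})$ values on $\calG_m$. Each value has probability $2^{-t_1m}$. So $\nu(\calG_m)\to 0$ as $m\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~A]
The map $\sigma$ of Definition~\ref{defsigma} is equivariant. By Lemmas~\ref{fragment}, \ref{continuous} and~\ref{sharp}, $G^{\sigma(x)}$ fixes $x$, $\sigma$ is continuous, and $\sigma(x)$ has at most $n$ points.

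Let $\widetilde\sigma$ be another equivariant map with finite values such that $G^{\widetilde\sigma(x)}$ fixes $x$. Then $\sigma(x)\subset\widetilde\sigma(x)$ by Definition~\ref{defsigma}. The group $G^{\sigma(x)}$ fixes $x$, so it preserves the finite set $\widetilde\sigma(x)$. Its orbits in $X\setminus\sigma(x)$ are infinite. Hence $\widetilde\sigma(x)=\sigma(x)$.

Finally let $G=T$. Since $S^1$ is compact, continuity shows that $\{x\,;\,\sigma(x)=\emptyset\}$ is open and closed. It consists of global fixed points. If $M$ is connected and the action is not trivial, it is therefore empty.
\end{proof}

\section{Examples and complements}
\label{sec.examples}

We first test the hypotheses and the conclusion of Theorem~A.

\begin{ex}
(Sharpness of the bound). Let $T$ act smoothly on the circle as in \cite{GS}, and diagonally on the torus $(S^1)^n$. Up to the conjugacy with the standard action, $\sigma(x_1,\ldots,x_n)=\{x_1,\ldots,x_n\}$. So the bound $n$ is attained, and the cardinality of $\sigma(x)$ need not be constant on a connected manifold.
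\end{ex}

\begin{ex}
(Actions by homeomorphisms). The group $F$ is countable and left-orderable, so it acts on the line with a free orbit. Adding a point at infinity gives an action on a closed manifold with $\sigma(x)=(0,1)$ for some $x$. Likewise, the suspension of the standard action of $T$ is a non-trivial action on $S^2$ with two global fixed points. Thus Theorem~A, and the corollary below, fail for homeomorphisms.
\end{ex}

\begin{corol}
\label{euler}
If $T$ acts non-trivially by $C^{1+\alpha}$ diffeomorphisms on a closed connected $n$-manifold $M$, then every element of prime order $p>n$ acts freely. The Euler characteristic of $M$ is zero.
\end{corol}

\begin{proof}
All orbits on $S^1$ of an element of prime order $p$ have $p$ points. If this element fixed $x$, it would preserve the non-empty set $\sigma(x)$, and so $p\le n$. Now $T$ contains elements of every order: permute cyclically the intervals of a standard dyadic partition. Hence the Euler characteristic of $M$ is divisible by every prime $p>n$.
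\end{proof}

The remaining corollaries only need class $C^1$.

\begin{corol}
\label{measure}
Let $\Gamma$ be a group of orientation-preserving homeomorphisms of the line, and let $\Gamma_c$ be its subgroup of compactly supported elements. Suppose that $\Gamma$ can send any compact interval into any non-empty open interval. Let $\Gamma$ act by $C^1$ diffeomorphisms on a closed manifold. Then $\Gamma_c'$ acts trivially on every minimal set. If $\Gamma/\Gamma_c$ is amenable, every minimal set carries an invariant probability measure.
\end{corol}

\begin{proof}
For each compact interval, the subgroup of elements supported in it is doubling. The derived groups of these subgroups form a directed family with union $\Gamma_c'$. By Theorem~B and compactness, $\Gamma_c'$ fixes a point of any minimal set $Y$. Being normal, it fixes all of $Y$. If $\Gamma/\Gamma_c$ is amenable, then so is $\Gamma/\Gamma_c'$.
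\end{proof}

This applies to $F$, which therefore acts on each minimal set through $\Z^2$. It also applies to the groups of \cite{Mo} and \cite{LoMo}. They contain a topological conjugate of the standard action of $F$, and their groups of germs at infinity are solvable.

\begin{corol}
Let $Y$ be a minimal set of a $C^1$ action of $T$ on a closed manifold. Either $Y$ is a fixed point, or there is a continuous equivariant map $\pi:Y\to S^1$ such that $T^{\{\pi(y)\}}$ fixes $y$ for all $y\in Y$.
\end{corol}

\begin{proof}
The set $\mathcal{R}$ of pairs $(y,p)\in Y\times S^1$ such that $T^{\{p\}}$ fixes $y$ is closed and invariant. The group $T^{\{p\}}$ is the directed union of the groups $G_I'$ with $p\notin I$. So $\mathcal{R}$ is not empty, by Theorem~B, and it projects onto $Y$. If $(y,p)$ and $(y,p')$ lie in $\mathcal{R}$ with $p\ne p'$, then $\sigma(y)=\emptyset$, and $Y=\{y\}$ by Lemma~\ref{fragment}. Otherwise $\mathcal{R}$ is the graph of a map, which is continuous because $\mathcal{R}$ is closed.
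\end{proof}

\section{Towards Theorem~\ref{technical} - Derivatives of random products}
\label{sec.towards}

We use the notation of Theorem~\ref{technical}. Of Section~\ref{sec.proofs}, only the definitions of $\delta$ and of the cost, and Lemma~\ref{cost}, are needed.

For $y\in M$, let $\mathcal{P}_y$ be the space of scalar products on $T_yM$. With its symmetric metric it is a $\mathrm{CAT}(0)$ space, see \cite[Chapter~II.10]{BH}. For $g\in\Gamma$, let $m(g)\in\mathcal{P}_y$ be the pull-back by $D_yg$ of the scalar product of $T_{gy}M$. We normalize the metric so that
\begin{equation}
\mathrm{dist}\,(m(g),m(g'))=\delta(g'g^{-1},gy)\, .
\label{distance}
\end{equation}
In particular $\delta(fg,y)\le\delta(f,gy)+\delta(g,y)$. Let $D_0$ be the maximum of $\delta(g,y)$ over $y\in M$ and $g\in S\cup\{s_0,s_1\}$. The same bound holds for the inverses of these elements.

The following inequality is due to Enflo \cite{En}. We include its short proof.

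\begin{lemma}
\label{enflo}
Let $f$ be a map from the cube $\{0,1\}^L$ to a $\mathrm{CAT}(0)$ space. Suppose that adjacent vertices have images at distance at most $e$. Then the mean of $\mathrm{dist}\,(f(\epsilon),f(\bar\epsilon))^2$ over all pairs $\epsilon,\bar\epsilon$ of opposite vertices is at most $Le^2$.
\end{lemma}

\begin{proof}
In a $\mathrm{CAT}(0)$ space, the sum of the squares of the diagonals of a quadrilateral is at most the sum of the squares of its sides. Apply this to the quadrilaterals
$$
f(\epsilon,0),\; f(\bar\epsilon,0),\; f(\bar\epsilon,1),\; f(\epsilon,1) \qquad (\epsilon\in\{0,1\}^{L-1})
$$
and average over $\epsilon$. The mean for $f$ is then at most $e^2$ plus the average of the means for its two restrictions to $\{0,1\}^{L-1}$. The lemma follows by induction on $L$.
\end{proof}

\begin{lemma}
\label{onescale}
Let $h,h'$ be independent and uniform in $S^{W_j}$. For every $y\in M$,
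$$
\mathbb{E}\;\delta\big(P_j(h')P_j(h)^{-1},P_j(h)y\big)\le(2j+2)\,2^{j/2}D_0\, .
$$
\end{lemma}

\begin{proof}
For $\epsilon\in\{0,1\}^{W_j}$, let $h^\epsilon(w)$ be $h(w)$ if $\epsilon(w)=0$, and $h'(w)$ otherwise. Put $f(\epsilon)=m(P_j(h^\epsilon))$. Changing one coordinate $w$ of $\epsilon$ multiplies $P_j(h^\epsilon)$ on the left by an element $(ab^{-1})_w$ with $a,b\in S$. This element is a word of length $2j+2$. By (\ref{distance}), Lemma~\ref{enflo} applies with $L=2^j$ and $e=(2j+2)D_0$.

For each $\epsilon$, the pair $(h^\epsilon,h^{\bar\epsilon})$ has the same law as $(h,h')$. So the mean square of the quantity in the statement is at most $Le^2$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

Lemma~\ref{onescale} controls the derivative at one point only. To control the maps on balls, we keep $j$ fixed and use the lemma many times along a longer word.

\begin{prop}
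\label{cheapwords}
For every $\eta>0$ there is a finite symmetric set $\Sigma\subset\Gamma$ such that the following holds for all large $l$, with $N=2^l$. For every $y\in M$, there is a set $\calG\subset S^{W_l}$ with at least $(1-\eta)q^N$ elements such that, for all $h,h'\in\calG$, the element $P_l(h')P_l(h)^{-1}$ is given by a word in $\Sigma$ whose cost at $P_l(h)y$ is at most $2\eta N$.
\end{prop}

\begin{proof}
Fix $j$ so large that
\begin{equation}
4(1+D_0)+1+(2j+2)\,2^{j/2}D_0\le\eta^2\,2^j\, .
\label{choiceofj}
\end{equation}
Let $\Sigma$ consist of $s_0^{\pm1},s_1^{\pm1}$ and of all elements $P_j(h')P_j(h)^{-1}$ with $h,h'\in S^{W_j}$.

Let $l=k+j$. Since $W_l=W_k\times W_j$, an element $h\in S^{W_l}$ is a family $(h^u)_{u\in W_k}$ of elements of $S^{W_j}$. For $h,h'\in S^{W_l}$ we have
$$
P_l(h')P_l(h)^{-1}=P_k(b)\, , \qquad \mbox{where } b(u)=P_j(h'^u)P_j(h^u)^{-1}\in\Sigma\, .
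$$
Let $V(h,h')$ be the standard word for $P_k(b)$. It is a word in $\Sigma$. Let $\Lambda(h,h')$ be its cost at $P_l(h)y$.

We estimate the mean of $\Lambda(h,h')$ for independent uniform $h,h'$. The letters $s_i^{\pm1}$ contribute at most $4\cdot 2^k(1+D_0)$. By (\ref{recursion}), the letters applied before $b(u)$ have product $s_u^{-1}\prod_{v<u}b(v)_v$. Since the different conjugates commute, $b(u)$ is therefore applied at the point $P_j(h^u)y_u$, where
$$
y_u=s_u^{-1}\prod_{v<u}P_j(h'^v)_v\;\prod_{v>u}P_j(h^v)_v\;y\, .
$$
The point $y_u$ is independent of $(h^u,h'^u)$. By Lemma~\ref{onescale}, the letter $b(u)$ contributes at most $1+(2j+2)2^{j/2}D_0$ to the mean. Summing over $u$ and using (\ref{choiceofj}), we get
$$
\mathbb{E}\,\Lambda(h,h')\le\eta^2N\, .
$$

By Markov's inequality, $\Lambda(h,h')>\eta N$ with probability at most $\eta$. Hence there is $h_*\in S^{W_l}$ such that
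$$
\calG=\{h\in S^{W_l}\; ;\;\Lambda(h_*,h)\le\eta N\}
$$
has at least $(1-\eta)q^N$ elements. For $h,h'\in\calG$, take the word $V(h_*,h')\,V(h_*,h)^{-1}$. It represents $P_l(h')P_l(h)^{-1}$. Its cost at $P_l(h)y$ is $\Lambda(h_*,h)+\Lambda(h_*,h')\le 2\eta N$.
\end{proof}

\section{Proof of Theorem~\ref{technical}}
\label{sec.technical}

One more ingredient is needed, in order to isolate a single conjugate of $K$. It is an elementary relative of the Sauer--Shelah lemma.

Let $\calA\subset S^{W_l}$. We say that $w\in W_l$ is {\it left-free}\, for $\calA$ if there are elements $h_a\in\calA$, $a\in S$, that agree with each other at all $v<w$ and satisfy $h_a(w)=a$. We define {\it right-free}\, in the same way, with $v>w$. We say that $w$ is {\it free}\, if it is both.

\begin{lemma}
\label{free}
Suppose that $|\calA|\ge q^Ne^{-\vartheta N}$, where $N=2^l$. Then at most $2q\vartheta N$ elements of $W_l$ are not free for $\calA$. If $w$ is free and $a,b\in S$, then $[a,b]_w=[f,g]$, where $f$ and $g$ both have the form $P_l(h')P_l(h)^{-1}$ with $h,h'\in\calA$.
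\end{lemma}

\begin{proof}
Let $m$ be the number of indices that are not left-free. Choose the coordinates of an element of $\calA$ in increasing order. At each of these $m$ indices there are at most $q-1$ possibilities, whatever the earlier choices. Hence
$$
|\calA|\le q^N(1-1/q)^m\le q^Ne^{-m/q}\, ,
$$
and $m\le q\vartheta N$. The same bound holds on the right.

Let $w$ be free. With $h_a$ as in the definition of left-free, the element $h_ah_1^{-1}$ of $K^{W_l}$ is trivial at all $v<w$ and equals $a$ at $w$. Right-freeness likewise gives a quotient of two elements of $\calA$ that is trivial at all $v>w$ and equals $b$ at $w$. The commutator of these two quotients equals $[a,b]$ at $w$ and is trivial elsewhere. Now apply the homomorphism $P_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{technical}]
Let $\Sigma$ and $\calG$ be given by Proposition~\ref{cheapwords}, and let $\rho$ be given by Lemma~\ref{cost} for $\Sigma$. Note that $\rho$ does not depend on $l$ or $y$. Put
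$$
z_h=P_l(h)y\, ,\qquad \lambda=e^{2\eta N}\, ,\qquad r=e^{-9\eta N}\, .
$$
Partition $M$ into at most $Cr^{-n}$ sets of diameter at most $r$. Divide $\calG$ into classes according to the set that contains $z_h$. The classes with fewer than $\eta q^Nr^n/C$ elements contain at most $\eta q^N$ elements in all. For large $l$, every other class has at least $q^Ne^{-10n\eta N}$ elements. By Lemma~\ref{free}, with probability at least
$$
1-2\eta-20nq\eta\ge 1-22nq\eta\, ,
$$
the random element $h$ belongs to a class $\calA$ for which the random index $w$ is free. Fix such $h$ and $w$, and write $z=z_h$.

\vspace{0.1cm}

\noindent {\it Claim}. Let $f=P_l(h'')P_l(h')^{-1}$ with $h',h''\in\calA$. If $r\le R\le\rho/(2\lambda)$, then $f$ maps $B(z,R)$ into $B(z,3\lambda R)$.

\vspace{0.1cm}

Indeed, $f$ sends $z_{h'}$ to $z_{h''}$, and both points are within distance $r$ of $z$. Moreover $f$ is given by a word of cost at most $2\eta N$ at $z_{h'}$. A point of $B(z,R)$ is within distance $2R\le\rho/\lambda$ of $z_{h'}$. By Lemma~\ref{cost}, its image is within distance $2\lambda R$ of $z_{h''}$. This proves the claim.

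Let $a,b\in S$. By Lemma~\ref{free}, $[a,b]_w$ is a product of four elements of the form considered in the claim. For large $l$ we have $(3\lambda)^4r=81e^{-\eta N}\le\rho$. So the claim can be applied four times, starting from $R=r$, and
$$
|[a,b]_w\,z-z|\le 81e^{-\eta N}\, .
$$
Finally, $s_w^{-1}$ is a word of length $l=\log_2N$ in $s_0^{-1},s_1^{-1}$. It is therefore $N^{C'}$-Lipschitz for a constant $C'$. For $x=s_w^{-1}z$ we obtain
$$
|[a,b]x-x|\le 81N^{C'}e^{-\eta N}\le e^{-\eta N/2}
$$
when $l$ is large. None of the conditions imposed on $l$ depends on $y$, so the proof is complete.
\end{proof}

\end{document}
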